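# SIMPLICIAL ARRANGEMENTS ARE RIGID

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that an irreducible simplicial arrangement of dimension at least three has no nontrivial deformation, real or complex, that preserves its intersection lattice. Consequently it is defined over a number field, and its lattice has only finitely many real realizations up to linear equivalence. This answers a question of Cuntz. We show that any line arrangement with moduli has a certain pair of commuting elements in its fundamental group, and that the structure behind Deligne's $K(\pi,1)$ theorem forbids such a pair.

## I. DEFINITIONS AND INTRODUCTION

Let $\mathcal A=\{H_1,\dots,H_n\}$ be an arrangement of linear hyperplanes in $\mathbb R^d$ or $\mathbb C^d$ with intersection $\{0\}$, and let $l_H$ be a linear form defining $H$. Write $\mathcal M(\mathcal A)$ for the set of points of $\mathbb C^d$ at which no $l_H$ vanishes. We call $\mathcal A$ *irreducible* if its forms cannot be divided into two nonempty sets spanning complementary subspaces. A real arrangement is *simplicial* if each of its chambers is an open simplicial cone.

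A *realization* of $\mathcal A$ is an $n$-tuple of linear forms on $\mathbb C^d$ having the same dependent subsets as $(l_{H_1},\dots,l_{H_n})$. The realizations form a complex algebraic variety $\mathcal R(\mathcal A)$. Two of them are *equivalent* if a linear automorphism carries each hyperplane of the first to the corresponding hyperplane of the second. We call $\mathcal A$ *rigid* if every realization in its connected component of $\mathcal R(\mathcal A)$ is equivalent to it.

Simplicial arrangements go back to Melchior [Me], and in 1972 Deligne [De] proved that their complements $\mathcal M(\mathcal A)$ are $K(\pi,1)$ spaces. The other classical examples of $K(\pi,1)$ arrangements are the supersolvable ones [FR, Te], which can depend on any number of parameters. Saito proposed freeness as a criterion for the $K(\pi,1)$ property. Edelman and Reiner [ER] refuted this with a one-parameter family, using Randell's isotopy theorem [Ra] to carry a topological obstruction from some members of the family to the others. For arrangements in general, realization spaces can be arbitrarily complicated [Mn].

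It has not been known whether the arrangements in Deligne's theorem can move at all, apart from the obvious deformations of two-dimensional factors. Cuntz [Cu1] computed fields of definition for the examples in Grünbaum's catalogue [Gr], and enumerated the simplicial arrangements of at most 27 lines [Cu2]. In 2020 he asked whether the moduli space of an irreducible real simplicial arrangement is always finite, and conjectured that it is [Cu3, §§3, 5]. He also found complex line arrangements that satisfy the numerical criterion for simpliciality and do have moduli.

Manecke and Sanyal [MS] verified that all the examples then known are projectively unique. Rigidity has also been proved for irreducible Euclidean $\vee$-systems [Vs], which form a special class of simplicial arrangements [BPV]. The catalogue of examples has meanwhile turned out to be incomplete once more [Si].

In the next section we state that all irreducible simplicial arrangements of dimension at least three are rigid, deduce that their real moduli spaces are finite, and reduce the proof to dimension three. No classification is used. As in [ER], we carry a topological property along a family, but we find that property at the boundary of the family. In §III we show that a degenerating line arrangement has a pair of commuting loops which we call a cylinder. In §IV we show that a simplicial arrangement has none. This plan is modelled on Thurston's compactness theorem for acylindrical 3-manifolds [Th].

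## II. THE RIGIDITY THEOREM

**Theorem 2.1.** *Every irreducible simplicial arrangement in $\mathbb R^d$, $d\ge3$, is rigid.*

**Corollary 2.2.** *Let $\mathcal A$ be an irreducible simplicial arrangement in $\mathbb R^d$, $d\geq 3$. Then*

(1) *up to the action of $GL_d(\mathbb R)$, only finitely many real arrangements have the intersection lattice of $\mathcal A$;*

(2) *in suitable real coordinates, the hyperplanes of $\mathcal A$ are defined over a number field.*

We need two elementary facts. For the second, compare [CM, §3]. Write $\mathcal A|_X$ for the arrangement that $\mathcal A$ induces on an intersection $X$ of its hyperplanes.

**Lemma 2.3.** *Let $\mathcal A$ be irreducible.*

(1) *A complex linear automorphism preserving each hyperplane of $\mathcal A$ is a scalar.*

(2) *If $\mathcal A$ is simplicial and $d\ge3$, then $\mathcal A|_H$ is simplicial and irreducible for every $H\in\mathcal A$.*

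*Proof.* (1) Each $l_H$ is an eigenvector of the transpose. If two eigenvalues occurred, the eigenspace decomposition would make $\mathcal A$ reducible.

(2) Faces of simplicial cones are simplicial, so $\mathcal A|_H$ is simplicial. Suppose that it is reducible. Then the dual space is a sum $U_1+U_2$, where $U_1\cap U_2=\mathbb R\,l_H$, both summands have dimension at least two, and every form of $\mathcal A$ lies in one of them. On the affine space $l_H=1$, the other hyperplanes therefore cut out a product of two affine arrangements. Each factor has positive dimension and has a vertex.

If all the hyperplanes of the first factor passed through that vertex, their forms would span a complement of $U_2$, and $\mathcal A$ would be reducible. So some hyperplane misses the vertex. The intersection lines through the vertex span the factor, so this hyperplane meets one of them. Thus the first factor has a bounded edge, and so does the second. The cone over the product of these edges is a face of $\mathcal A$ that is not simplicial, a contradiction. $\square$

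When $d=3$ we regard $\mathcal A$ as a set of *lines* in the projective plane, and call their intersection points *vertices*. Irreducibility then means that every point is missed by at least two lines. For a loop $\gamma$ in $\mathcal M(\mathcal A)\subset\mathbb C^3$, let $\operatorname{lk}_H(\gamma)$ be the winding number of $l_H$ along $\gamma$. Say that $\gamma$ is *local at* a vertex $p$ if it is freely homotopic to loops in arbitrarily small neighborhoods of a nonzero vector representing $p$.

A *cylinder at $p$* is a pair of commuting elements $g,\delta\in\pi_1(\mathcal M(\mathcal A))$ such that

(C1) $g$ is local at $p$, and $\operatorname{lk}_H(g)>0$ for at least two lines $H$ through $p$;

(C2) $\operatorname{lk}_L(\delta)$ takes at least two values as $L$ ranges over the lines missing $p$.

*Proof of Theorem 2.1.* Let $d=3$. An irreducible arrangement that is not rigid has a cylinder by Theorem 3.1 below, and a simplicial arrangement has none by Theorem 4.1.

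Now let $d\ge4$, and work with complexified hyperplanes. Let $\{H'\mid H\in\mathcal A\}$ be a realization joined to $\mathcal A$ by a path in $\mathcal R(\mathcal A)$. The path induces a path of realizations of each $\mathcal A|_H$. By Lemma 2.3(2) and induction, there are linear isomorphisms $\varphi_H:H\to H'$ with
$$\varphi_H(H\cap L)=H'\cap L'\qquad\text{for all }L\in\mathcal A.$$
For $H\ne L$ the arrangement $\mathcal A|_{H\cap L}$ is also irreducible. Hence $\varphi_H$ and $\varphi_L$ are proportional on $H\cap L$.

Scale $\varphi_{H_1}$ and $\varphi_{H_2}$ to agree on $X=H_1\cap H_2$. Together they define an automorphism $\varphi$ of $\mathbb C^d$. If $L\in\mathcal A$ does not contain $X$, then $L$ is spanned by $L\cap H_1$ and $L\cap H_2$. On each of these subspaces $\varphi$ is a multiple of $\varphi_L$. The two multiples agree, because $\dim(L\cap X)=d-3>0$. So $\varphi|_L$ is a multiple of $\varphi_L$, and $\varphi(L)=L'$.

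If $H\supset X$, choose $L\in\mathcal A$ not containing $X$. Then $H=X+(H\cap L)$, and $\varphi$ sends both summands into $H'$. Thus $\varphi$ is an equivalence. $\square$

*Proof of Corollary 2.2.* Suppose that $\varphi$ is an equivalence between two real realizations. By Lemma 2.3(1), $\bar\varphi$ is a multiple of $\varphi$. Hence some nonzero multiple of $\varphi$ is real.

Simpliciality of a real arrangement depends only on its intersection lattice [CG], since the lattice determines the numbers of chambers and of faces of codimension one. Theorem 2.1 therefore applies to every real point of $\mathcal R(\mathcal A)$. This variety has finitely many connected components, which proves (1).

The real points of $\mathcal R(\mathcal A)$ form a semialgebraic set defined over $\mathbb Q$. By Tarski's theorem, the points with algebraic coordinates are dense in this set. One of them therefore lies in the component of $\mathcal A$, which proves (2). $\square$

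## III. LINE ARRANGEMENTS THAT MOVE

The arrangements in this section need not be real.

**Theorem 3.1.** *An irreducible arrangement in $\mathbb C^3$ that is not rigid has a cylinder.*

We first find coordinates adapted to a degeneration. Let $\mathbb K$ be the field of convergent Puiseux series in $t$, whose elements we evaluate at small $t>0$. Let $\operatorname{ord}$ be its valuation, with $\operatorname{ord}0=\infty$. A *chart* is a basis $x,y,z$ of the linear forms on $\mathbb K^3$. In a given chart, each line over $\mathbb K$ *tends to* a complex line, obtained by dividing its equation by a coefficient of least order and putting $t=0$.

To *rescale* a coordinate is to multiply it by a rational power of $t$. Changing the chart amounts to moving in the Bruhat–Tits building, as in the study of limits of arrangements by Keel and Tevelev [KT]. We need no results about the building.

**Lemma 3.2.** *Let $\mathcal B$ be an irreducible line arrangement over $\mathbb K$. Suppose that four vertices on some line of $\mathcal B$ have a cross-ratio tending to $0$. Then there are a chart and a partition $\mathcal B=I\sqcup S\sqcup F$ with the following properties, where $p=(1:0:0)$.*

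(a) *The lines of $I$ tend to $x=0$, those of $F$ tend to $z=0$, and each line of $S$ tends to a line $y=az$ with $a\in\mathbb C$.*

(b) *The lines $y=0$ and $y=z$ belong to $S$.*

(c) *If two lines of $S$ have the same limit, then both pass through $p$.*

(d) *The set $I$ is nonempty, and some line of $S\cup F$ misses $p$.*

*Proof. Case 1: some four concurrent lines of $\mathcal B$ have a cross-ratio tending to $0$.*

Choose a chart in which these four lines are
$$y=0,\qquad y=c_1z,\qquad y=c_2z,\qquad z=0,$$
with $\operatorname{ord}c_1>\operatorname{ord}c_2$, and in which $x=0$ is also a line of $\mathcal B$. Rescale $y$ so that every line of $\mathcal B$ through $p$ tends to $y=0$ or to $z=0$, with at least two tending to each.

The lines missing $p$ have equations $x+ay+bz=0$. By irreducibility, the pairs $(a,b)$ are not all zero. Let $A$ be the least order of the $a$'s, and $B$ the least order of the $b$'s. After a further small rescaling of $y$ we have $A\ne B$. Interchanging $y$ and $z$ if necessary, assume $B<A$.

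Take $t^{-r}x$ as the new first coordinate, with $r$ slightly larger than $B$. Among the lines missing $p$, those with $\operatorname{ord}b=B$ now tend to $z=0$, and the others tend to $x=0$. Both kinds occur.

Let $S$ be the set of lines through $p$ that tend to $y=0$. They have equations $y=cz$ with $\operatorname{ord}c>0$. Choose such a coefficient $c_0$ of least order, and take $y/c_0$ as the new second coordinate. This multiplies the coefficient of $y$ in every equation by $c_0$, so the lines outside $S$ keep their limits. Dividing those lines into $I$ and $F$ by their limits, we obtain (a)–(d).

*Case 2: no four concurrent lines of $\mathcal B$ have a cross-ratio tending to $0$.*

Call a chart with a partition $(I,S,F)$ *admissible* if (a) holds and

- $|I|\ge2$ and $F\neq\emptyset$;
- the lines of $S$ have at least two different limits;
- the lines of $S\cup F$ are not concurrent.

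We first construct one. Let $H$ be the line in the hypothesis. Choose a chart in which $H$ is $y=0$, the lines $x=0$ and $z=0$ belong to $\mathcal B$, and the four given vertices have $x/z=0,c_1,c_2,\infty$ with $\operatorname{ord}c_1>\operatorname{ord}c_2$. Rescale $x$ so that every vertex on $H$ tends to $(0:0:1)$ or to $(1:0:0)$, with at least two tending to each. The lines other than $H$ then fall into two classes, with equations
$$x+cy+\varepsilon z=0\qquad\text{and}\qquad z+cy+\varepsilon x=0,\qquad \operatorname{ord}\varepsilon>0.$$

By irreducibility, the coefficients $c$ are not all zero. After a small rescaling of $x$, their least orders in the two classes differ. By symmetry we may assume that the smaller occurs in the second class. Rescale $y$ to make it $0$.

Let $I$ be the first class, let $F$ consist of the lines tending to $z=0$, and let $S$ be the rest. Then $F$ contains $z=0$, while $S$ contains $H$ and a line with a different limit. The set $S\cup F$ contains $H$ and lines meeting $H$ at two different vertices, so it is not concurrent. The partition is therefore admissible.

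Now take an admissible chart and partition with $|S|$ minimal. We claim that the lines of $S$ have distinct limits. Suppose instead that the set $S_1$ of all lines of $S$ with some given limit has at least two elements. Note that $S_1\ne S$.

Replace $y$ by the equation of one line of $S_1$, normalized to have coefficient $1$ at $y$. This preserves admissibility. The lines of $S_1$ now have equations
$$y=az+bx,\qquad \operatorname{ord}a>0,\quad \operatorname{ord}b>0,$$
and exactly one of the pairs $(a,b)$ is zero. Let $A$ and $B$ be the least orders of the $a$'s and of the $b$'s. A sufficiently small rescaling of $x$ changes no limits, and allows us to assume $A\ne B$.

The lines of $S_1\cup I$ are not concurrent. Indeed, two of them tend to $y=0$ and two tend to $x=0$. If these four were concurrent they would have a cross-ratio tending to $0$, contrary to the assumption of Case 2.

Take $t^{-\min(A,B)}y$ as the new second coordinate. The lines of $I$ still tend to $x=0$, and all the lines of
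$$F_1=F\cup(S\setminus S_1)$$
now tend to $z=0$. There are two possibilities.

- If $A<B$, the lines of $S_1$ tend to lines $y=az$, not all the same. Since $S_1\cup F_1=S\cup F$, the partition $(I,S_1,F_1)$ is admissible.
- If $B<A$, they tend to lines $y=bx$, not all the same. Since $|F_1|\ge2$ and $S_1\cup I$ is not concurrent, the partition $(F_1,S_1,I)$ is admissible once $x$ and $z$ are interchanged.

Both contradict minimality, and the claim follows.

Finally, take equations $l_1,l_2$ for two lines of $S$, normalized so that $l_i$ tends to $y-a_iz$. Use
$$x,\qquad \frac{l_1}{a_2-a_1},\qquad \frac{l_1-l_2}{a_2-a_1}$$
as the new chart. This change of coordinates is invertible at $t=0$, preserves (a), and gives (b). Condition (c) is vacuous by the claim, and (d) follows from admissibility. $\square$

*Proof of Theorem 3.1. Step 1: a degeneration.* An irreducible line arrangement contains four lines, no three of which are concurrent. Every realization is equivalent to exactly one arrangement in which these four lines have prescribed positions. The arrangements normalized in this way form a quasi-projective variety. Since $\mathcal A$ is not rigid, it lies on an irreducible algebraic curve in this variety. Let $C$ be the normalization of that curve.

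Some cross-ratio of four vertices on a line is nonconstant on $C$. Otherwise all vertices on the four fixed lines would be fixed, because each of these lines already carries three fixed vertices. Every other line contains at least two of those vertices, and would be fixed as well.

The nonconstant cross-ratio has a zero on the smooth completion of $C$. Let $t$ be a local parameter there. We obtain an arrangement $\mathcal B$ over $\mathbb K$ to which Lemma 3.2 applies. For small $t>0$, its value $\mathcal B_t$ is joined to $\mathcal A$ by a smooth path of realizations.

Randell's isotopy theorem [Ra], an application of Thom's isotopy lemma, covers such a path by an isotopy of $\mathbb C^3$ carrying each plane to the corresponding plane. The isotopy preserves winding numbers and locality at each vertex. It therefore suffices to find a cylinder for one $\mathcal B_t$.

*Step 2: a region of the complement.* Use the chart of Lemma 3.2, and work in the affine plane $z=1$ of $\mathbb C^3$. Choose a closed disc $D$ about $0$ in the $y$-plane whose interior contains all the numbers $a$ in (a). In particular it contains $0$ and $1$.

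Each nonzero $x$-coordinate of an affine vertex is a Puiseux series, so its argument has a limit as $t\to0$. Choose a complex number $u$ of modulus $1$ whose argument differs from all these limits, and put
$$\rho=\{su\mid s\ge1\}.$$
The following statements hold for all small $t$.

(i) A line of $I$ meets $\mathbb C\times D$ only where $|x|<1$.

(ii) Over $|x|\le1$, the lines of $S$ are pairwise disjoint graphs of functions with values in the interior of $D$. No two of them meet over $\rho$.

(iii) No line of $F$ meets $(\{|x|\le1\}\cup\rho)\times D$.

Statement (i) follows from (a). Statement (ii) follows from (a), (c) and the choice of $u$, since lines of $S$ through $p$ are horizontal. For (iii), write a line of $F$ as $1+\varepsilon_1x+\varepsilon_2y=0$ with $\varepsilon_i\to0$. If $\varepsilon_1=0$, it misses $\mathbb C\times D$. Otherwise its points with $y\in D$ satisfy $x=-\varepsilon_1^{-1}(1+o(1))$, uniformly in $y$. The number $-\varepsilon_1^{-1}$ tends to infinity, and it is the $x$-coordinate of a vertex on the line $y=0$. So (iii) follows from the choice of $u$.

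Fix such a $t$. For $s\ge1$, let $D_s$ be the disc $\{su\}\times D$ with its intersections with the lines removed. All its punctures come from $S$.

For a line $y=a+bx$ of $S$, the function $s\mapsto|a+bsu|$ is convex, and at $s=1$ it is smaller than the radius of $D$. If the line passes through $p$, then $b=0$ and its puncture stays fixed. Otherwise its puncture reaches $\partial D$ exactly once and never returns. Choose $y_0\in\partial D$ different from these finitely many exit points, and take $(u,y_0)$ as base point.

*Step 3: the loop $\delta$.* Put
$$\delta(\theta)=(ue^{i\theta},y_0),\qquad0\le\theta\le2\pi.$$
By (ii) and the isotopy extension theorem, the complement of the lines of $S$ in $\{|x|\le1\}\times D$ is a trivial bundle over the unit disc. The trivialization can be taken to be the identity on $\partial D$ and on the fiber $D_1$. By (i) and (iii), the part of this bundle over the unit circle lies in $\mathcal M(\mathcal B_t)$. Hence $\delta$ commutes with every based loop in $D_1$.

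The disc $\{|x|\le1\}\times\{y_0\}$ meets each line of $I$ once and misses all the other lines. So $\operatorname{lk}_L(\delta)$ is $1$ for $L\in I$ and $0$ for $L\in S\cup F$. No line of $I$ passes through $p$, and (C2) now follows from (d).

*Step 4: the loop $g$.* Join $D_s$ to the base point along $\rho\times\{y_0\}$. We claim that every based loop in $D_s$ is homotopic to one in $D_1$.

Push the loop into the interior of the disc, except at $y_0$. On an interval of values of $s$ without exits, the punctures move without colliding, so we can carry the loop backwards by an isotopy. This remains possible at the preceding exit time, when the additional punctures lie on $\partial D\setminus\{y_0\}$. The loop is compact and misses those punctures, so it can be moved to a slightly smaller value of $s$. There are finitely many exit times, and the claim follows.

Take $s$ very large and let $g$ be the positively oriented boundary of $D_s$. By the claim and Step 3, $g$ commutes with $\delta$. It winds once around each of the lines $y=0$ and $y=z$.

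Multiplication by a nonzero scalar is isotopic to the identity on $\mathcal M(\mathcal B_t)$. Dividing by $su$, we see that $g$ is freely homotopic to the loop
$$\Bigl(1,\ \frac{y}{su},\ \frac1{su}\Bigr),\qquad y\in\partial D.$$
Its class is independent of large $s$, and it converges to $(1,0,0)$ as $s\to\infty$. So $g$ is local at $p$, and (C1) holds. $\square$

## IV. CENTRALIZERS IN DELIGNE'S GROUPOID

**Theorem 4.1.** *A simplicial arrangement in $\mathbb R^3$ has no cylinder.*

For Coxeter arrangements this can be deduced from the theory of parabolic closures in Artin groups [CGGW]. We give a direct argument for all simplicial arrangements. The joins of powers of an element used below are related to the swaps of González-Meneses and Marin [GM].

We recall what is needed from [De]; see also [Be, Example 3.4] and [HH, §4]. Draw an arrow from each chamber to each adjacent chamber. A *positive path* is a sequence of consecutive arrows, and it is *minimal* if it crosses no hyperplane twice. *Deligne's groupoid* is obtained by inverting the arrows and identifying minimal positive paths with the same endpoints. It is the fundamental groupoid of $\mathcal M(\mathcal A)$, with one base point in each chamber. An arrow represents a positive half-turn around the wall that it crosses.

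Fix a chamber $C_0$, and let $P$ be the set of morphisms starting at $C_0$. Write $a\le b$ if $b$ is $a$ followed by a positive path. If $a$ ends at the chamber $C$, let $a\Delta$ be $a$ followed by a minimal positive path from $C$ to $-C$. For a simplicial arrangement of any dimension, the following statements hold.

(D1) The relation $\le$ is a partial order that makes $P$ a lattice.

(D2) The map $a\mapsto a\Delta$ is an automorphism of this lattice. We have $a\le b\le a\Delta$ exactly when $b$ is $a$ followed by a minimal positive path.

(D3) Given $a,b\in P$, we have $b\le a\Delta^m$ for all large $m$.

The group $\pi_1(\mathcal M(\mathcal A))$ consists of the elements of $P$ that end at $C_0$. It acts on $P$ on the left by lattice automorphisms commuting with $\Delta$.

For $a\in P$ and $H\in\mathcal A$, let $h_H(a)$ count the crossings of $H$ in $a$, with inverse arrows counted negatively. This is well defined, since minimal positive paths with the same endpoints cross the same hyperplanes. Each $h_H$ is order preserving, and
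$$h_H(a\Delta)=h_H(a)+1,\qquad h_H(\gamma a)=2\operatorname{lk}_H(\gamma)+h_H(a)\quad(\gamma\in\pi_1).$$

*Proof of Theorem 4.1.* Let $g$ satisfy (C1) at a vertex $p$, and let $\delta$ commute with $g$. We show that (C2) fails. Let $v$ be a real vector representing $p$. Call a line of $\mathcal A$ *remote* if it misses $p$. A chamber has $v$ in its closure exactly when it lies on the same side as $v$ of the plane of every remote line.

Choose $C_0$ with $v$ in its closure. The chambers having $v$ in their closure correspond to the chambers of the two-dimensional arrangement $\mathcal A_p$ formed in $\mathbb R^3/\mathbb Rv$ by the planes containing $v$. This gives a functor from the groupoid of $\mathcal A_p$ to that of $\mathcal A$, induced by the inclusion of a small ball about $v$. After conjugating $g$ and $\delta$ simultaneously, we may assume that $g$ is in its image.

Put
$$c_k=1\vee g\vee g^2\vee\dots\vee g^k.$$
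By (D3) for $\mathcal A_p$, the elements $1,g,\dots,g^k$ have an upper bound $b$ that crosses no remote line. Since $1\le c_k\le b$,
$$h_L(c_k)=0\qquad\text{for every remote }L.\tag{1}$$
On the other hand $c_k\ge g^k$. So by (C1), there are two lines $H,H'$ through $p$ with
$$h_H(c_k)\ge2k,\qquad h_{H'}(c_k)\ge2k.\tag{2}$$

Choose $m$ with $\Delta^{-m}\le\delta\le\Delta^m$. Multiplying on the left by $g^i$ and using $g^i\delta=\delta g^i$, we get $g^i\Delta^{-m}\le\delta g^i\le g^i\Delta^m$. Taking joins over $0\le i\le k$ gives
$$c_k\Delta^{-m}\le\delta c_k\le c_k\Delta^m.$$
For $-m\le j\le m$ define
$$e_{k,j}=c_k\Delta^j\wedge\delta c_k.$$
Then $e_{k,-m}=c_k\Delta^{-m}$ and $e_{k,m}=\delta c_k$. Since $e_{k,j}\Delta=c_k\Delta^{j+1}\wedge\delta c_k\Delta$, we also have
$$e_{k,j}\le e_{k,j+1}\le e_{k,j}\Delta\qquad(-m\le j<m).\tag{3}$$

For fixed $j$, the sequence $e_{k,j}$ increases with $k$. If $L$ is remote, the integers $h_L(e_{k,j})$ lie between $-m$ and $m$ by (1). Hence there is a $k_0$ such that all these integers are independent of $k$ for $k\ge k_0$. Let $E_j$ be the chamber at which $e_{k_0,j}$ ends.

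We claim that the closure of $E_j$ contains $v$ or $-v$. Take $k$ much larger than $k_0$, and consider a positive path leading from $e_{k_0,j}$ to $e_{k,j}$. It crosses no remote line. By (2) and the inequality $e_{k,j}\ge c_k\Delta^{-m}$, it crosses both $H$ and $H'$. So two consecutive arrows of the path cross different lines through $p$, and the chamber between them has both of these lines as walls.

That chamber is a simplicial cone, so any two of its walls meet in one of its edges. Its closure therefore contains $v$ or $-v$. No remote line separates it from $E_j$, and the claim follows.

Let $\sigma_j$ be the sign for which $\sigma_jv$ lies in the closure of $E_j$. By (3) and (D2), we pass from $e_{k_0,j}$ to $e_{k_0,j+1}$ along a minimal positive path. This path crosses every remote line once if $\sigma_j\ne\sigma_{j+1}$, and crosses none if $\sigma_j=\sigma_{j+1}$. Summing over $j$, we find for every remote $L$ that
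$$2\operatorname{lk}_L(\delta)+m\;=\;h_L(e_{k_0,m})-h_L(e_{k_0,-m})\;=\;\#\{j\mid\sigma_j\ne\sigma_{j+1}\}.$$
The right side does not depend on $L$. $\square$

Thus the lattices in Cuntz's complex examples [Cu3] can have no real point on any positive-dimensional component of their moduli spaces. More generally, this holds for every irreducible lattice of rank at least three that satisfies the numerical criterion for simpliciality.

Two stronger statements are not proved here. We obtain finitely many real realizations, but we do not show that the chamber complex determines a unique one, as it does in the examples of [MS]. Nor do we exclude that the lattice of a real simplicial arrangement has an additional positive-dimensional component of complex moduli containing no real point. Randell's theorem gives no way to compare such a component with the real arrangement.
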